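# A Polylogarithmic Approximation for DAG Edge Deletion and Length-Bounded Cut

Claude

*Autonomous unpublished manuscript*

**Abstract.** DAG Edge Deletion asks for a cheapest set of edges meeting every path of $k$ edges in a directed acyclic graph. The best known approximation ratio is $0.549(k+1)$, due to Kalantarzadeh, Klein, and Reis, and $k$ may be polynomial in the size $n$ of the graph.

We give a randomized polynomial time $(\log n)^{O(1)}$-approximation for every $k$. The same guarantee holds for DAG Vertex Deletion. For polynomially bounded lengths and durations, it also holds for Length-Bounded Cut in directed graphs and for the deadline version of the discrete time-cost tradeoff problem. No length bound or deadline is relaxed. The algorithm rounds a tree of constant-level Sherali–Adams relaxations. The tree is grown on demand, and a quadratic potential shows that it stays polynomial in size.

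## 1 Introduction

In DAG Edge Deletion, DED($k$), the input is a DAG with edge costs and an integer $k$. We must remove a cheapest set of edges so that no path with $k$ edges survives. DAG Vertex Deletion, DVD($k$), is the analogous problem for vertices.

Kenkre, Pandit, Purohit, and Saket [KPPS15] gave a $k$-approximation for DED($k$). Klein and Wexler improved this to $\frac23(k+1)$, and Kalantarzadeh, Klein, and Reis [KKR25] to $0.549(k+1)$. These ratios are measured against a path LP whose integrality gap is at least $(k+1)/2$ (see [KKR25]). The known hardness factors are also linear in $k$, but are proved only for constant $k$. As [KKR25] point out, the approximability is not understood when $k$ grows with the input.

Two older problems are in the same position.

- In the *discrete time-cost tradeoff problem*, jobs are partially ordered and each has several options, given by an integer duration and a cost. We must choose options of least total cost so that every chain of jobs meets a deadline.
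- In *Length-Bounded Cut*, we have a digraph with integer lengths $\ell_e\ge0$, costs $c_e\in[0,\infty]$, vertices $s,t$, and an integer $L\ge1$. We must delete a cheapest set of edges so that $\operatorname{dist}(s,t)\ge L$.

To our knowledge, no polynomial time $n^{o(1)}$-approximation was known for any of the four problems. We prove the following, where $n$ counts vertices and edges (and options, for the time-cost tradeoff problem).

**Theorem 1.1.** *There are an absolute constant $C$ and a randomized polynomial time algorithm for Length-Bounded Cut that, with high probability, returns a feasible solution of cost $O(\log^C n\cdot\log 2L)\cdot\mathrm{OPT}$.*

**Theorem 1.2.** *DED($k$) and DVD($k$) have randomized polynomial time $O(\log^{C+1}n)$-approximations, with $k$ part of the input. The discrete time-cost tradeoff problem with durations at most $t_{\max}$ has a randomized polynomial time $O(\log^Cn\cdot\log(nt_{\max}))$-approximation.*

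Theorem 1.1 extends to vertex cuts by splitting vertices. It extends to undirected graphs, at a factor of 2, by orienting each edge both ways. The proof gives $C=176$. We have not optimized this exponent or the running time, and the algorithm is not practical.

### 1.1 Hardness Results and Other Related Work

Under the Unique Games Conjecture, none of the four problems has a constant factor approximation [Sve13, KPPS15, Lee17]. A proof of the conjecture was recently announced [OAI26]; we do not use it. For Directed Multicut, Chuzhoy and Khanna [CK09] proved hardness $2^{\Omega(\log^{1-\epsilon}n)}$. Theorem 1.2 shows that DAG deletion is much easier, under their complexity assumption.

For the time-cost tradeoff problem, Skutella [Sku98] gave a $t_{\max}$-approximation and a bicriteria algorithm. Daboul, Held, and Vygen [DHV20] gave a $d/2$-approximation for instances of depth $d$. For unit-length Length-Bounded Cut, Baier et al. [BEH+10] obtained ratios $O(|V|^{2/3})$ for edges and $O(|V|^{1/2})$ for vertices. Chlamtáč and Kolman [CK20] improved the constants for bounded $L$.

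Several of our tools are known:

- repeated reweighting by distance labels [Gol95];
- randomly shifted intervals of labels [GT00];
- exponential shifts [MPX13];
- the use of $\log\log n$ scales of volume growth [Sey95];
- energy increments [FK99] and Rademacher–Menshov chaining.

Guruswami and Sinop [GS12] also compute only the part of a hierarchy that a rounding algorithm reads. They use the ellipsoid method, whereas we control the adaptivity through a strongly convex objective.

### 1.2 Formulation with Potentials

A solution to Length-Bounded Cut can be written as a potential $Y$ with $Y(t)-Y(s)\ge L$. The deleted edges are those $e=(u,v)$ with $Y(v)-Y(u)>\ell_e$. A relaxation describes a random potential. Its mean may stretch every edge slightly, and we want a nearby function that stretches only a few edges.

If an increase of the mean comes from an event of small probability $\nu$, we can magnify it by $1/\nu$ and keep a random $\nu$ fraction of its level sets. This concentrates the stretch on fewer edges. To find such events, we smooth the mean. Locally, the smoothed function behaves like $Y$ clipped to a window $[Y(a),Y(b)]$ of small expected width, so wide windows are rare.

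We recurse on each class of widths. Each outcome has just one width, so the LP cost is divided among these subproblems rather than duplicated. The multiplicative loss is $1+O(1/\log n)$ per level.

The recursion has depth $O(\log n/\log\log n)$. A Sherali–Adams relaxation [SA90] of that level would be too large, so we create subproblems only when the rounding asks for them.

### 1.3 Organization of the Paper

Section 2 reduces both theorems to one proposition. Section 3 defines the relaxation and the rule for growing it. Section 4 rounds it, and Section 5 bounds its size.

## 2 Algorithmic Framework

We enlarge $n$ to a power of two exceeding a large absolute constant. Let $q$ be the least power of two with $q\ge\log_2n$, and set
$$\eta=q^{-2},\quad \gamma=q^{-3},\quad K=q^{22},\quad J=\log_2K,\quad \Delta=n^2,\quad R_i=\Delta/K^i .$$
Let $D$ be the least integer with $K^D\ge n^4$. Then $D\le q$, $K^D\le n^5$ and $J=O(\log q)$. Inequalities between these parameters are asserted for large $q$.

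**Proposition 2.1.** *Suppose that all lengths are at least 1, and that deleting some set of cost at most $B$ makes $\operatorname{dist}(s,t)\ge\Delta$. In polynomial time we can find, with probability at least $1/2$, a set of cost at most $K^6B$ whose deletion makes $\operatorname{dist}(s,t)\ge2\Delta/K^2$.*

*Proof of Theorem 1.1.* Delete all edges of cost zero, and stop if this suffices. By trying geometrically increasing values, we may assume that $\mathrm{OPT}\le B\le2\,\mathrm{OPT}$.

Suppose the current graph has deficit $L'=L-\operatorname{dist}(s,t)\ge1$. Discard the vertices not reachable from $s$. For $e=(u,v)$ put
$$\hat\ell_e=\ell_e+\operatorname{dist}(s,u)-\operatorname{dist}(s,v)\ge0,\qquad \ell'_e=1+\lfloor\hat\ell_e\Delta/L'\rfloor .$$
Deleting an optimal solution makes the $\hat\ell$-distance at least $L'$, and hence the $\ell'$-distance at least $\Delta$. Apply Proposition 2.1 to $\ell'$, repeating until it succeeds. Afterwards, each simple $s$–$t$ path has $\hat\ell$-length at least
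$$(2\Delta/K^2-n)L'/\Delta\ge L'/K^2 .$$
So the deficit shrinks by a factor $1-K^{-2}$. It is an integer, so $O(K^2\log2L)$ iterations remove it. The total cost is $O(K^8\log2L)\cdot\mathrm{OPT}$. ∎

*Proof of Theorem 1.2.* Consider a DAG with edge durations $t_e\le t_{\max}$, in which we delete edges until every path has duration at most $T$. Number its vertices $1,\dots,n'$ in topological order. Give $e=(u,v)$ length $t_{\max}(v-u)-t_e\ge0$. For every $v$, add an edge $(s,v)$ of length $t_{\max}v$ and an edge $(v,t)$ of length $t_{\max}(n'-v)$, both of infinite cost. A path of duration $z$ becomes an $s$–$t$ path of length $t_{\max}n'-z$. So this is Length-Bounded Cut with $L=t_{\max}n'-T$.

DED($k$) is the case $t_e=1$, $T=k-1$. For the other two problems, split each vertex $v$ into $v^-$ and $v^+$. Make the original edges or precedence constraints undeletable, with duration 0.

For DVD($k$), join $v^-$ to $v^+$ by an edge of duration 1 and cost $c_v$, and take $T=k-1$. For a job with durations $t_1<\dots<t_r$ and costs $c_1>\dots>c_r$, use $r$ parallel edges with these durations, as in [Sku98]. The first is undeletable and the $j$-th costs $c_{j-1}-c_j$. This subtracts the unavoidable cost $c_r\ge0$ from the objective, and adding it back can only improve the ratio. ∎

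The rest of the paper proves Proposition 2.1.

## 3 The Relaxation

### 3.1 Nodes and Cells

A *local random function* $Y$ specifies a joint distribution for the values on every set of at most four vertices, with consistent marginals. The values are multiples of $R_D$ in $[0,\Delta]$. This takes polynomially many variables and linear constraints. Any pointwise inequality involving at most four vertices holds in expectation. Define
$$F(v)=\mathbb E\,Y(v),\qquad d(u,v)=\mathbb E\,(Y(v)-Y(u))_+,\qquad \rho(u,v)=d(u,v)+d(v,u),$$
$$M_{ab}(v)=\mathbb E\min\{(Y(v)-Y(a))_+,\ (Y(b)-Y(a))_+\}.$$
Both $d$ and $\rho$ satisfy the triangle inequality. Also $F(v)-F(u)=d(u,v)-d(v,u)$, and
$$-d(v,u)\le M_{ab}(v)-M_{ab}(u)\le d(u,v),\qquad M_{ab}(v)\le\min\{d(a,v),d(a,b),F(v)\}.\tag{1}$$
For an edge $e=(u,v)$, let
$$\alpha_e=\mathbb P[Y(v)>Y(u)],\qquad x_e=\mathbb P[Y(v)-Y(u)>\ell_e].$$

The relaxation is a tree of *nodes*. A node has:

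- a depth $i\le D$;
- a height $h\in[R_i,\Delta]$, which is a power of two, and a density $\nu=R_i/h$;
- its own local random function $Y$ on all of $V$, with values in $[0,h]$;
- a capacity $m\ge1$ and a set $W$ of at most $m$ *registered* vertices.

The set $W$ may grow over time, and does not affect the constraints of this subsection. At every node,
$$d(u,v)\le\alpha_e\ell_e+hx_e\quad\text{for } e=(u,v).\tag{2}$$

The root has $i=0$, $h=\Delta$, $m=n$ and $W=V$. There we require $Y(s)=0$, $Y(t)=\Delta$, $x_e=0$ whenever $c_e>B$, and $\sum_{e:\,c_e\le B}c_ex_e\le B$.

A *cell* at a node of depth $i<D$ is given by a nonempty set $A\subseteq W$ and a distribution $\sigma$ on $W^2$. It has $2(J+1)$ children of depth $i+1$, which share a capacity and a registered set. For each $j=0,\dots,J$ there are two children of height $h_j=2^jh/K$, and thus of density $\nu_j=2^{-j}\nu$. Put $h_{-1}=0$.

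- **Window child $j$**, of weight $\omega=1$. Draw $(a,b)\sim\sigma$ and let $H=(Y(b)-Y(a))_+$. Its function is $\min\{(Y-Y(a))_+,H\}$ if $j$ is the least index with $H\le h_j$, and 0 otherwise.
- **Layer child $j$**, of weight $\omega=2\eta$. Draw $a$ uniformly from $A$. Its function is $\min\{(Y-Y(a))_+,h_j\}-\min\{(Y-Y(a))_+,h_{j-1}\}$.

Each child has its own local random function $Y'$. We require only that, for all $u,v$, the law of $(Y'(u),Y'(v))$ is the one given by its formula. The formula involves at most four vertices, so this is a linear constraint. Primes will denote quantities at a child. Let $\zeta=1+2\eta(J+1)$.

**Lemma 3.1.** *The relaxation is feasible for every tree. In any feasible solution, every cell satisfies*
$$\sum_{\rm windows}F'(v)=\mathbb E_\sigma M_{ab}(v),\qquad \sum_{\rm layers}F'(v)=\mathbb E_{a\in A}\,d(a,v).$$
*Moreover, $x'_e\le x_e$ and $\alpha'_e\le\alpha_e$ for each child, and summing over the children of the cell,*
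$$\sum\omega x'_e\le\zeta x_e,\qquad\sum\omega\alpha'_e\le\zeta\alpha_e .$$

*Proof.* At the root, take $Y=\min\{\operatorname{dist}(s,\cdot),\Delta\}$, with distances measured after deleting the promised set. Applying the formulas with independent random choices gives a true random function at every node. This proves feasibility.

The two identities follow from the definitions. Given $a,b,Y(a),Y(b)$, each child is a nondecreasing 1-Lipschitz function of $Y$, and at most one window child is nonzero. This gives the inequalities. ∎

### 3.2 Smoothing the Mean

Fix a node of depth $i<D$. Write
$$R=R_i,\qquad R'=R_{i+1},\qquad\beta=R'/q^4,\qquad r_g=32^{1-g}R'/q^8\quad(g\ge1).$$
Define
$$\phi_v(a)=(1-2\eta)\,d(v,a)+\eta\,d(a,v),$$
$$\psi_v(a,b)=(1-\eta)\big(d(a,v)-M_{ab}(v)\big)+\eta\big(d(a,b)-M_{ab}(v)\big).$$
The two differences in $\psi$ are nonnegative, and are at most $d(b,v)$ and $d(v,b)$ respectively. Hence
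$$0\le\phi_v(a)\le\rho(v,a),\qquad0\le\psi_v(a,b)\le\rho(v,b),\qquad\phi_v(a)+\psi_v(a,b)\ge\eta\,d(a,b).\tag{3}$$
Let
$$\Gamma_{ab}(v)=(1-2\eta)F(a)+M_{ab}(v)-\eta\,d(a,b)=(1-2\eta)F(v)+\phi_v(a)-\psi_v(a,b).$$
For $v\in W$, we take a soft version of $\min_a\max_b\Gamma_{ab}(v)$:
$$\tilde F(v)=-\beta\ln\sum_{a\in W}\Big(\sum_{b\in W}e^{\Gamma_{ab}(v)/\beta}\Big)^{-1}.$$
The gradient of this expression with respect to the array $(\Gamma_{ab})$ is a probability distribution on $W^2$, which we call $\sigma_v$. Put $X_a=e^{-\phi_v(a)/\beta}$, $X_{ab}=e^{-\psi_v(a,b)/\beta}$ and $P_a=\sum_{b\in W}X_{ab}$. Then
$$\tilde F(v)=(1-2\eta)F(v)-\beta\ln\sum_a\frac{X_a}{P_a},\qquad\sigma_v(a,b)=\frac{X_aX_{ab}/P_a^2}{\sum_{a'}X_{a'}/P_{a'}}.\tag{4}$$

**Lemma 3.2.** *Let $u,v\in W$.*

- *(a)* $|\tilde F(v)-(1-2\eta)F(v)|\le q\beta$.
- *(b)* $\tilde F(v)-\tilde F(u)\le d(u,v)$.
- *(c)* $\mathbb E_{\sigma_v}d(a,b)\le3R'/q$.
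- *(d) If $\rho(u,v)\le22r_1$, then $\sigma_v\le(1+\gamma/4)\sigma_u$ pointwise, and*
$$\big|\tilde F(v)-\tilde F(u)-\mathbb E_{\sigma_u}[M_{ab}(v)-M_{ab}(u)]\big|\le\gamma\rho(u,v).$$

*Proof.* By (3), $X_v=X_{av}=1$ and all the $X$'s are at most 1. So $1\le P_a\le n$ and $1/n\le\sum_aX_a/P_a\le n$, which gives (a).

It also gives $\sigma_v(a,b)\le nX_aX_{ab}$. By (3), therefore, $\eta\,d(a,b)\le\beta\ln(n/\sigma_v(a,b))$. The entropy of $\sigma_v$ is at most $2\ln n$, so taking expectations gives (c).

Next, $\Gamma_{ab}(v)-\Gamma_{ab}(u)=M_{ab}(v)-M_{ab}(u)$. Integrate the gradient along the segment between these two arrays. Since the gradient is a probability vector, (1) gives (b).

Changing every entry of the array by at most $z$ changes each entry of the gradient by a factor of at most $e^{4z/\beta}$. Under the hypothesis of (d), this factor is at most $e^{88/q^4}\le1+\gamma/4$ along the whole segment. Both claims of (d) follow. ∎

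### 3.3 Growing the Tree

At a node of capacity $m$, let
$$Q_g=K^{2^g},\qquad n_g=m/Q_g,\qquad\operatorname{Ball}(v,r)=\{u\in W:\rho(u,v)\le r\}.$$
The *level* of $v\in W$ is the least $g\ge1$ with $|\operatorname{Ball}(v,r_g)|\ge n_g$. It is at most $\log_2q$. So every level that occurs satisfies
$$r_g\ge R'/q^{13}.\tag{5}$$
Each cell also has a level $g$. Its children have capacity $m$ if $g=1$, and $2n_{g-1}$ if $g\ge2$.

The algorithm starts with the root alone and proceeds in *rounds*. In each round it computes a feasible solution, chosen as in Section 5, and calls Visit(root, $V$). The procedure Visit($N,U$) receives a node $N$ and a set $U$ of vertices registered at $N$. It does nothing at depth $D$. At smaller depths it acts as follows.

For each $g$, choose a maximal set of level-$g$ vertices of $U$ at pairwise $\rho$-distance greater than $2r_g$. Call these *pivots*. There are at most $Q_g$ of level $g$, since their balls of radius $r_g$ are disjoint. For a pivot $p$ of level $g$, let
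$$U_p=\{v\in U:\rho(p,v)\le22r_g\}.$$
A level-$g$ cell $(A,\sigma)$ at $N$ *serves* $p$ if the following hold.

- **(S1)** All but at most $K^{-2}|A|$ vertices $a\in A$ have $\rho(p,a)\le4r_g$.
- **(S2)** $\sum_{a,b}\big(\sigma(a,b)-(1+\gamma)\sigma_p(a,b)\big)_+\le K^{-2}$.
- **(S3)** Registering $U_p$ at the cell's children would not exceed their capacity.

Process each pivot $p$ in turn.

1. If no cell serves $p$, create one with $A=\operatorname{Ball}(p,r_g)$ and $\sigma=\sigma_p$. Register $U_p$ at its children and end the round.
2. Otherwise fix a cell serving $p$. If part of $U_p$ is not registered at its children, register it and end the round.
3. Otherwise call Visit($N',U_p$) for every child $N'$ of this cell.

Step 1 respects capacities. For $g=1$ this is immediate. For $g\ge2$ we have $U_p\subseteq\operatorname{Ball}(p,r_{g-1})$, and this ball has fewer than $n_{g-1}$ vertices. In particular $n_{g-1}>1$.

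We stop at the first round in which Visit(root, $V$) runs to completion.

**Lemma 3.3.** *In that round, every call Visit($N,U$) at depth $i$ satisfies*
$$F(v)\le R_i\ \text{ for }v\in U,\qquad\alpha_e\le\nu\ \text{ for edges }e\text{ inside }U.\tag{6}$$
*If a cell $(A,\sigma)$ serves a pivot $p$ of level $g$ in this call, then for all $v\in U_p$,*
$$\big|\mathbb E_\sigma[M_{ab}(v)-M_{ab}(p)]-(\tilde F(v)-\tilde F(p))\big|\le\tfrac12\eta r_g,\qquad\big|\mathbb E_{a\in A}d(a,v)-d(p,v)\big|\le\tfrac{17}4r_g.\tag{7}$$

*Proof.* At the root, (6) is trivial. Assume it for a call. We prove (7) for this call and (6) for its children.

By (S2), $\|\sigma-\sigma_p\|_1\le3\gamma$. With (1) and Lemma 3.2(d), the first error in (7) is at most $4\gamma\cdot22r_g\le\eta r_g/2$.

For the second, the vertices $a$ near $p$ contribute error at most $4r_g$. For the others, both $d(a,v)$ and $d(p,v)$ lie in $[0,F(v)]\subseteq[0,R]$. By (S1) and (5), they contribute at most $K^{-2}R\le r_g/4$.

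Children with $j=0$ have $\alpha'_e\le\alpha_e\le\nu=\nu_0$. It remains to bound $F'$ for all children, and $\alpha'_e$ for $j\ge1$. Let $e=(u,v)$ lie inside $U_p$.

For a layer child, (7) gives $F'(v)\le\mathbb E_{a\in A}d(a,v)\le27r_g\le R'$. An increase along $e$ requires $Y(v)-Y(a)>h_j/2$. By Markov's inequality, $\alpha'_e\le54r_g/h_j\le R'/h_j=\nu_j$.

For a window child, write $\sigma\le(1+\gamma)\sigma_p+\sigma'$, where $\sigma'\ge0$ has mass at most $K^{-2}$. By (1) and Lemma 3.2(c),
$$F'(v)\le6R'/q+K^{-2}R\le R' .$$
An increase along $e$ requires both $H>h_j/2$ and $Y(v)>Y(u)$. Use the first condition on $\sigma_p$ and the second on $\sigma'$. This gives $\alpha'_e\le12R'/(qh_j)+K^{-2}\nu\le\nu_j$. ∎

The same bounds on $F'$ apply to every $v\in U_p$, whether or not it is the head of an edge.

## 4 Rounding

We build a random function $f:U\to\mathbb R$ for each call Visit($N,U$) of the final round, from the bottom up. Different calls use independent randomness. Put $\Lambda=6K/\eta$ and $\theta_i=(1+1/q)^{D-i}\le3$.

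**Lemma 4.1.** *At depth $i$, the function constructed below always satisfies $|f-F|\le R_{i+1}$ on $U$. For each edge $e=(u,v)$ inside $U$, there are random variables $S,Z\ge0$ with*
$$f(v)-f(u)\le\Lambda\theta_i(\nu\ell_eS+Z),\tag{8}$$
*and*
$$\begin{aligned}\mathbb E[e^S-1]&\le2\eta\theta_i\,\alpha_e/\nu,\\ \mathbb E Z&\le\eta\theta_i\,hx_e,\\ \nu\,\mathbb P[Z>0]&\le(D-i+1)\theta_iK^4x_e+q^{D-i}R_D.\end{aligned}\tag{9}$$

Here $S$ measures stretch proportional to the length of the edge, which we can tolerate. The variable $Z$ measures a jump, for which we may have to delete the edge.

### 4.1 The Construction

At depth $D$, take $f=F$. Now let $i<D$, and fix a pivot $p$ of level $g$ and its chosen cell. For $v\in U$ define
$$\Phi(v)=\tilde F(v)+\eta F(v),$$
$$\Phi_p(v)=\Phi(v)+\eta\big(\rho(p,v)-12r_g\big)=\tilde F(v)+2\eta\,d(p,v)+\eta F(p)-12\eta r_g .$$
Let $C_p=\tilde F(p)-\mathbb E_\sigma M_{ab}(p)+\eta F(p)-12\eta r_g$, and put $\hat\Phi_p=C_p+\sum\omega F'$, summing over the children of the cell. By Lemma 3.1 and (7),
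$$|\hat\Phi_p-\Phi_p|\le9\eta r_g\quad\text{on }U_p.\tag{10}$$

For a child with index $j$ and weight $\omega$, let $\kappa=\omega2^{-j}\le1$. Choose a continuous staircase function $\chi$ with $\chi(0)=0$, whose slope is periodic with period $R_{i+2}$. The slope is $2^j$ on an interval making up a $\kappa$ fraction of the period, and 0 elsewhere. The phase is uniform and independent of everything else. Then $|\chi(z)-\omega z|\le\omega R_{i+2}$ for all $z$.

Let $f'$ be the function built for the child, and set
$$f_p=C_p+\sum_{\rm children}\chi(f').$$
By induction, on $U_p$ we have
$$|f_p-\hat\Phi_p|\le4(J+1)R_{i+2}\le\varepsilon:=R'/q^{21}.\tag{11}$$

Finally, draw independent exponential variables $\xi'_p$ of mean $R'/q^{18}$. Put $\xi_p=\min\{\xi'_p,R'/q^{16}\}$ and
$$f(v)=\frac1{1-\eta}\min_{p:\ v\in U_p}\big(f_p(v)-\xi_p\big).$$
By (5), every pivot satisfies
$$\varepsilon+\xi_p+2R_{i+2}\le\eta r_g.\tag{12}$$

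### 4.2 Proof of Lemma 4.1

We use downward induction on $i$.

**Accuracy.** Each $v\in U$ lies within $2r_g$ of a pivot of its own level $g$. For that pivot, (10)–(12) give $f_p(v)\le\Phi(v)$. For every pivot with $v\in U_p$, they give $f_p(v)-\xi_p\ge\Phi(v)-22\eta r_g$. So
$$\Phi(v)-r_1\le(1-\eta)f(v)\le\Phi(v).\tag{13}$$
By Lemma 3.2(a), $|\Phi-(1-\eta)F|\le q\beta$. Hence $|f-F|\le R'$.

**Long edges and the base case.** Suppose that $i=D$ or $d(u,v)>R_{i+2}$. By accuracy and (2),
$$f(v)-f(u)\le3K\,d(u,v)\le6K\max\{\alpha_e\ell_e,\ hx_e\}.$$
If $\alpha_e\ell_e\ge hx_e$, take $S=\eta\alpha_e/\nu$ and $Z=0$. Then $S\le\eta$ by (6), and (8) and (9) hold.

Otherwise take $S=0$ and $Z=\eta hx_e$. Only the last inequality of (9) needs checking. If $i<D$, then $R_{i+2}<2hx_e$, so $\nu\le2K^2x_e$. If $i=D$, then $x_e>0$ forces $h>\ell_e\ge1$, so $\nu\le R_D$.

From now on, assume that $i<D$ and $d(u,v)\le R_{i+2}$.

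**One child.** Suppose $u,v\in U_p$. Let $S',Z'$ be given by induction for a child with index $j$ and weight $\omega$. Starting at $f'(u)$, lay down two consecutive intervals of lengths $\Lambda\theta_{i+1}\nu_j\ell_eS'$ and $\Lambda\theta_{i+1}Z'$. Write the increases of $\chi$ over them as $\Lambda\theta_{i+1}\nu\ell_eS''$ and $\Lambda\theta_{i+1}Z''$. Since $\chi$ is nondecreasing, their sum is at least $\chi(f'(v))-\chi(f'(u))$.

We always have $0\le S''\le S'$. Over the random phase, $S''$ has mean $\kappa S'$ and $Z''$ has mean $\omega Z'$. An interval of length $z$ meets the rising part of $\chi$ with probability at most $\kappa+z/R_{i+2}$. Using convexity of $e^z-1$, $\kappa\nu=\omega\nu_j$ and $\nu h=K^2R_{i+2}$, we obtain
$$\begin{aligned}\mathbb E[e^{S''}-1]&\le2\eta\theta_{i+1}\,\omega\alpha'_e/\nu,\\ \mathbb E Z''&\le\eta\theta_{i+1}h\,\omega x'_e,\\ \nu\,\mathbb P[Z''>0]&\le\omega\big((D-i)\theta_{i+1}K^4x'_e+q^{D-i-1}R_D\big)+54K^3x'_e.\end{aligned}$$

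**One pivot.** Let $S_p$ and $Z_p$ be the sums of $S''$ and $Z''$ over the children. These children are independent, and there are at most $q/2$ of them. By Lemma 3.1 and (6),
$$\mathbb E[e^{S_p}-1]\le e^z-1\le(1+12\eta)z,\quad\text{where }z=2\eta\theta_{i+1}\zeta\alpha_e/\nu\le12\eta.$$
Similarly,
$$\mathbb E Z_p\le\eta\theta_{i+1}\zeta hx_e,$$
$$\nu\,\mathbb P[Z_p>0]\le(D-i)\theta_{i+1}\zeta K^4x_e+\tfrac12q^{D-i}R_D+54qK^3x_e.$$

**The minimum.** Let $p$ attain the minimum defining $f(u)$, and let $g$ be its level. If $v\in U_p$, take $(S,Z)=(S_p,Z_p)$. Then (8) holds because $\theta_{i+1}/(1-\eta)\le\theta_i$.

If $v\notin U_p$, then $\Phi_p(v)>\Phi(v)+10\eta r_g$. Lemma 3.2(b) and the triangle inequality give $\Phi_p(v)-\Phi_p(u)\le2d(u,v)\le2R_{i+2}$. By (10)–(13),
$$(1-\eta)f(u)\ge\Phi_p(u)-9\eta r_g-\varepsilon-\xi_p\ge\Phi(v)\ge(1-\eta)f(v).$$
So we may take $S=Z=0$.

The minimizer is correlated with $(S_p,Z_p)$, and we now bound this effect. Among the pivots with $u\in U_p$, let $\mathcal E_p$ be the event that $\hat\Phi_p(u)-\xi_p$ is within $2\varepsilon$ of the minimum of these quantities. By (11), $\mathcal E_p$ occurs whenever $p$ is the minimizer. It depends only on the shifts, so it is independent of $(S_p,Z_p)$.

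For every threshold $z$,
$$\mathbb P[\xi_p\ge z-2\varepsilon]\le e^{2/q^3}\,\mathbb P[\xi'_p>z]\le e^{2/q^3}\big(\mathbb P[\xi_p>z]+e^{-q^2}\big).$$
Condition on the other shifts, and let $z$ be the threshold above which $p$ is the strict minimizer of $\hat\Phi_p(u)-\xi_p$. There is at most one strict minimizer, so
$$\sum_p\mathbb P[\mathcal E_p]\le e^{2/q^3}(1+ne^{-q^2})\le1+\eta .$$
Thus $(S,Z)$ obeys the three bounds for one pivot, multiplied by $1+\eta$. These imply (9), because $(1+\eta)(1+12\eta)\zeta\le1+1/q$ and $108q\le K$. ∎

### 4.3 The Deleted Set

Take $f$ at the root, where $\nu=1$. Delete every edge $e=(u,v)$ with $f(v)-f(u)>K^2\ell_e/4$. Since $f(t)-f(s)\ge\Delta-2\Delta/K\ge\Delta/2$, every remaining $s$–$t$ path has length at least $2\Delta/K^2$.

By (9), $\mathbb E e^S\le2$ for each edge. So with probability at least $1-2/n$, every edge has $S\le2\ln n$. Then (8) gives $f(v)-f(u)\le K^2\ell_e/8$ whenever $Z=0$, so only edges with $Z>0$ are deleted.

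If $x_e=0$, then $\mathbb EZ=0$. Every other edge has $c_e\le B$ and
$$\mathbb P[Z>0]\le K^5x_e+q^DR_D\le K^5x_e+1/n .$$
The edges with $Z>0$ therefore have expected cost at most $(K^5+1)B$. Markov's inequality gives the cost bound of Proposition 2.1. It remains to bound the running time.

## 5 Running Time

### 5.1 Choosing the LP Solution

Give a node $N$ of depth $i$ and capacity $m$ the mass $\lambda_N=m^{31}K^{-31i}$. If $i<D$, introduce variables $y^\rho_{va},y^\phi_{va},y^\psi_{vab}$ for all $v,a,b\in V$. Impose
$$y^\rho_{va}\ge1-\frac{\rho(v,a)}{R_i},\qquad y^\phi_{va}\ge1-\frac{\phi_v(a)}{R_i},\qquad y^\psi_{vab}\ge1-\frac{\psi_v(a,b)}{R_i},$$
each only when all of its indices are registered at $N$. These constraints are linear. The variables with first index $v$ form the *row* $y_{N,v}$, with norm
$$\|y_{N,v}\|^2=\frac1m\sum_a(y^\rho_{va})^2+\frac1m\sum_a(y^\phi_{va})^2+\frac1{m^2}\sum_{a,b}(y^\psi_{vab})^2 .$$
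In each round we choose a feasible solution minimizing
$$\|y\|_*^2=\sum_N\frac{\lambda_N}{m_N}\sum_v\|y_{N,v}\|^2 .$$
This is a convex quadratic program with rational data, so it can be solved exactly in time polynomial in its size [KTK80]. At the optimum, a constrained $y$-variable equals the positive part of its lower bound, and an unconstrained one is zero. In particular, $\|y\|_*^2\le3\sum_N\lambda_N$.

Consider the first $\tau^*\le2^{q^2}$ rounds and all nodes created during them. Let $y^\tau$ be the optimum in round $\tau$, with zeros for nodes that do not yet exist. Define
$$\operatorname{Var}_N=\frac1{m_N}\sum_v\ \max_{\tau_1<\tau_2<\cdots}\ \sum_j\big\|y_{N,v}^{\tau_{j+1}}-y_{N,v}^{\tau_j}\big\|^2 ,$$
and set $\operatorname{Var}_N=0$ at depth $D$.

**Lemma 5.1.** $\sum_N\lambda_N\operatorname{Var}_N\le O(q^4)\sum_N\lambda_N$.

*Proof.* Regard the $y$-variables of future nodes as unconstrained. Constraints are only added, so the feasible $y$-vectors form a decreasing sequence of convex sets. The points $y^\tau$ are their points of minimum norm. Hence, for $\tau<\tau'$,
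$$\|y^{\tau'}-y^\tau\|_*^2\le\|y^{\tau'}\|_*^2-\|y^\tau\|_*^2 .$$
The squared increments over dyadic intervals of any one length therefore sum to at most $3\sum_N\lambda_N$. There are $O(q^2)$ lengths.

Every interval of rounds splits into $O(q^2)$ dyadic intervals, and nonoverlapping intervals use different ones. By Cauchy–Schwarz, each maximum in $\operatorname{Var}_N$ is at most $O(q^2)$ times the sum of that row's squared increments over all dyadic intervals. Summing over rows and nodes proves the lemma. ∎

### 5.2 Counting Cells

A cell is described by many vertices at once, so moving a few vertices cannot make it useless. The next lemma makes this precise.

**Lemma 5.2.** *At most $Q_g^{15}(1+\operatorname{Var}_N)$ cells of level $g$ are created at $N$.*

*Proof.* Write $Q=Q_g$ and $\delta=Q^{-6}$. If level $g$ occurs, then $K^2\le Q\le n^2$.

Keep a checkpoint for each row, initially its value in round 1. Say that $v$ *moves* when its row is more than $\delta$ from the checkpoint, and then reset the checkpoint. There are at most $mQ^{12}\operatorname{Var}_N$ moves.

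Split the rounds greedily into at most $1+2Q^{13}\operatorname{Var}_N$ *epochs*, so that fewer than $n_g/2$ moves occur in each epoch after its first round. Call a vertex *calm* in an epoch if it makes none of these moves.

The rows of a calm vertex $v$ at two rounds of the epoch are within $2\delta$ of each other. By (5), $R/r_g\le K^2$. So the number of vertices $a$ for which $y^\rho_{va}$ differs by more than $r_g/R$ between these rounds is at most
$$4m\delta^2K^4\le K^{-2}n_g.\tag{14}$$

Suppose two level-$g$ cells are created in the same epoch, in rounds $\tau_1<\tau_2$. Let their pivots be $p_1,p_2$ and their sets be $A_1,A_2$. We claim that $A_1\cap A_2$ contains no calm vertex.

The claim proves the lemma. Indeed, each set has more than $n_g/2$ calm vertices, and all the sets lie among at most $m$ registered vertices. So an epoch creates at most $2Q$ cells.

Suppose instead that $u\in A_1\cap A_2$ is calm. We show that the first cell serves $p_2$ in round $\tau_2$, contradicting the creation of the second.

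**(S1).** In round $\tau_1$, all of $A_1$ is within $2r_g$ of $u$. By (14), in round $\tau_2$ all but at most $K^{-2}|A_1|$ of its vertices are within $3r_g$ of $u$. These are within $4r_g$ of $p_2$.

**(S2).** We compare $\sigma_u$ in the two rounds using (4). Extend $X_a$ and $X_{ab}$ by zero to unregistered indices. Each of them is within $e^{-R/\beta}$ of $e^{-(1-y)R/\beta}$, where $y$ is the corresponding variable. By Cauchy–Schwarz, their changes between the two rounds satisfy
$$\frac1m\sum_a|X_a^{\tau_2}-X_a^{\tau_1}|\le z,\qquad\frac1{m^2}\sum_{a,b}|X_{ab}^{\tau_2}-X_{ab}^{\tau_1}|\le z,$$
where $z=2\delta R/\beta+2e^{-R/\beta}$.

In both rounds, $u$ has at least $n_g$ registered vertices within distance $2r_g$. By (3), therefore, $P_a\ge n_g/2$ for every registered $a$, and $\sum_aX_a/P_a\ge1/(2Q)$. So we may write the numerators in (4) as
$$X_aX_{ab}/\max\{P_a,n_g/2\}^2 .$$
In $\ell_1$ norm, this array is $(2/n_g)$-Lipschitz in each $X_a$ and $(12/n_g^2)$-Lipschitz in each $X_{ab}$. It thus changes by at most $14Q^2z$. After normalizing, and using $R/\beta=Kq^4$, we get
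$$\|\sigma_u^{\tau_1}-\sigma_u^{\tau_2}\|_1\le56Q^3z\le K^{-3}.$$
Lemma 3.2(d) gives $\sigma_{p_1}^{\tau_1}\le(1+\gamma/4)\sigma_u^{\tau_1}$ and $\sigma_u^{\tau_2}\le(1+\gamma/4)\sigma_{p_2}^{\tau_2}$. So the sum in (S2) is at most $2K^{-3}$.

**(S3).** For $g=1$ this is automatic, since only vertices registered at $N$ are registered at its children. Let $g\ge2$. Consider a vertex $v$ that has been registered at the first cell's children, or that belongs to $U_{p_2}$.

In some round between $\tau_1$ and $\tau_2$, it was within $22r_g$ of a pivot for which the cell satisfied (S1). It was then within $26r_g$ of at least half of $A_1$. If $v$ is calm, (14) gives an $a\in A_1$ with $y^\rho_{va}\ge1-27r_g/R>0$ in round $\tau_1$. So in that round $v$ was registered at $N$, and
$$v\in\operatorname{Ball}(p_1,28r_g)\subseteq\operatorname{Ball}(p_1,r_{g-1}).$$
This ball has fewer than $n_{g-1}$ vertices. Adding the vertices that are not calm gives fewer than $2n_{g-1}$ in total, as required. ∎

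**Lemma 5.3.** *The algorithm runs in polynomial time.*

*Proof.* Since $Q_1=K^2$ and $Q_g=Q_{g-1}^2$, we have
$$Q_1^{15}+\sum_{g\ge2}Q_g^{15}(2/Q_{g-1})^{31}\le2K^{30}.\tag{15}$$
By Lemma 5.2, the children of all cells at $N$ have total mass at most $(2q/K)\lambda_N(1+\operatorname{Var}_N)$. Lemma 5.1 then gives
$$\sum_N\lambda_N\le n^{31}+O(q^5/K)\sum_N\lambda_N ,$$
so $\sum_N\lambda_N\le2n^{31}$.

Every node has mass at least $K^{-31D}\ge n^{-155}$, so there are polynomially many nodes. Each round except the last creates a node or registers a vertex. Thus $\tau^*\le n^{O(1)}<2^{q^2}$, and the algorithm stops before reaching the assumed limit.

Finally, a call to Visit has at most $Q_g$ pivots of level $g$. By (15), its recursive calls have total mass at most half of its own. So each round makes polynomially many calls, and the rounding takes polynomial time as well. ∎

Together with Section 4 and the remarks on precision in Appendix A, this proves Proposition 2.1.

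## 6 Conclusion

The linear dependence on $k$ in the approximability of DAG deletion ends once $k$ exceeds a fixed power of $\log n$. Our algorithm gives no improvement for small $k$, where the $0.5(k+1)$ question of [KKR25] is not addressed here. It would be interesting to find the right power of $\log n$, and to remove the factor $\log2L$ for lengths written in binary.

## A Numerical Precision

When a cell is created, we store a rational distribution within $\ell_1$-distance $2^{-n}$ of $\sigma_p$. All the quadratic programs then have rational coefficients of polynomial size. The test (S2) may be answered either way when its sum lies between $K^{-2}/2$ and $K^{-2}$. Lemma 3.3 uses only the upper threshold, and Lemma 5.2 needs acceptance only for sums at most $3K^{-3}$.

The final function $f$ depends on the constants $C_p$, the phases and the shifts with Lipschitz constant $K^{O(D)}=n^{O(1)}$. So polynomially many bits suffice to compute it to within $1/n$. This error is absorbed in Section 4.3 by the slack in $f(t)-f(s)\ge\Delta/2$ and by the gap between $K^2\ell_e/8$ and $K^2\ell_e/4$.
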